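\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\WF}{\mathrm{WF}_{A}}
\newcommand{\Cc}{\mathscr C^\infty_c}

\title[Szeg\H o kernels without logarithmic term]{Meromorphic continuation of Szeg\H o kernels without logarithmic term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On a compact Sasakian manifold, the logarithmic term of the Szeg\H o kernel vanishes exactly when the Bergman coefficients $a_j$, $j\ge n+1$, vanish. We prove that these local conditions are equivalent to a global one: the Szeg\H o kernel continues meromorphically to the whole K\"ahler cone. Its polar set is then irreducible and uniformly transverse to the dilates of the manifold. No symmetry, algebraicity or closeness to a model is assumed. For a positive line bundle, the Bergman expansion is therefore a polynomial if and only if the generating function of the Bergman kernels is meromorphic on $\C$. As an application, the Lu--Tian conjecture, and the Ramadanov conjecture for circular domains, hold in every dimension for potentials of arbitrary size whose radius of analyticity exceeds a dimensional constant.
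\end{abstract}
\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

The Bergman functions of the powers of a positive line bundle $(L,h)$ over a compact complex manifold $M$ of dimension $n$ satisfy
\begin{equation}\label{eq:TYZ}
B_k\sim\Big(\frac k\pi\Big)^n\sum_{j\ge0}a_j(g)\,k^{-j},
\end{equation}
and they are the Fourier components of the Szeg\H o kernel of the circle bundle of $L^*$ \cite{Zel}. Lu and Tian \cite{LT} showed that $a_j=0$ for $j\ge n+1$ when this kernel has no logarithmic term. Palmieri and Shen \cite{PS} proved the equivalence of the two conditions on all compact Sasakian manifolds; for circle bundles see also \cite{EXX1,EXX2}.

The problem behind this correspondence is to find the metrics which satisfy the two conditions. Lu and Tian conjectured that for $\mathcal O(1)\to\CP^n$ they are the Fubini--Study metrics. This is known for $n=1$ and near the Fubini--Study metric \cite{LT}, and local rigidity has been extended to compact Hermitian symmetric spaces \cite{LPZ,LS}. Far from a model, the correspondence says only that one singularity of the kernel is a pole. In the examples where the kernel can be computed, however, \emph{all} its singularities are poles \cite{EZ,ALZ,LMZ,LZ}. We show that this always holds.

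\subsection{Compact Sasakian manifolds}
Let $(X,\eta,T)$ be a compact connected Sasakian manifold of dimension $2n+1\ge3$, with transverse metric $g^T$. Let $Y=X\times\mathbb R$ be its cone, and let $t$ be the second coordinate. For a circle bundle, $Y$ is $L^*$ minus the zero section and $t=\log|v|^2$. For $x\in X$, the Szeg\H o kernel $S(\cdot,x)$ of the volume form $dV_\eta=\frac{2^{-n}}{n!}\eta\wedge(d\eta)^n$ is holomorphic on $\{t<0\}$.

\begin{introthm}[Global continuation]\label{thm:A}
The following are equivalent:
\begin{enumerate}[label=\rm(\roman*)]
\item the logarithmic term of $S$ vanishes to infinite order on $X$;
\item $a_j(g^T)=0$ for all $j\ge n+1$;
\item for every $x\in X$, $S(\cdot,x)$ extends to a meromorphic function on $Y$.
\end{enumerate}
In this case the polar set $W$ of $S(\cdot,x)$ is irreducible. Outside a neighborhood of $x$, the norm of $dt|_W$ in the product metric has a positive lower bound on the regular part of $W$.
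\end{introthm}

The equivalence of (i) and (ii) is \cite[Thm.~2]{PS}. Near $x$, the set $W$ is the Segre variety of $x$. So each Segre variety of $X$, a priori only a germ, is part of a closed hypersurface of $Y$.

\subsection{Circle bundles and rigidity}
For line bundles, Theorem~\ref{thm:A} describes the terms which lie beyond all orders of \eqref{eq:TYZ}.

\begin{introthm}[The generating function]\label{thm:B}
Let $(L,h)\to M$ be positive, with $M$ compact and connected. Then $a_j(g)=0$ for all $j\ge n+1$ if and only if $\sum_kB_k(z)\lambda^k$ extends meromorphically to $\lambda\in\C$ for every $z\in M$. In this case, for every $z$ and $\varepsilon>0$,
\begin{equation}\label{eq:exp}
B_k(z)=\sum_{|\lambda_i|\le1/\varepsilon}P_i(k)\,\lambda_i^{-k}+O(\varepsilon^k),
\end{equation}
where the $\lambda_i$ are the poles and the $P_i$ are polynomials, both depending on $z$.
\end{introthm}

On a ball quotient, \eqref{eq:exp} comes from a Poincar\'e series \cite{LZ}. Theorem~\ref{thm:B} gives a formula of this type with no group present.

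For $R>1$ put
\[
O_R=\{([v],[w])\in\CP^n\times\CP^n:\ |v||w|<R\,|\langle v,w\rangle|\}.
\]
We call $f:\CP^n\to\mathbb R$ \emph{analytic of radius $R$} if it is the restriction to the diagonal of a function $\tilde f$ on $O_R$ which is holomorphic in the first variable and antiholomorphic in the second.

\begin{introthm}[Rigidity without smallness]\label{thm:C}
For every $n$ there is $R_n$ with the following property. Let $f$ be analytic of radius $R_n$, and let $h=e^{-f}h_{\rm FS}$ have positive curvature on $\mathcal O(1)\to\CP^n$.
\begin{enumerate}[label=\rm(\alph*)]
\item If the Szeg\H o kernel of the circle bundle has no logarithmic term, the curvature form of $h$ is the pull-back of $\omega_{\rm FS}$ by an automorphism.
\item If the Bergman kernel of $\Omega=\{v\in\C^{n+1}:|v|^2e^{f([v])}<1\}$ has no logarithmic term, $\Omega$ is a linear image of the ball.
\end{enumerate}
\end{introthm}

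No bound on $f$ or on the curvature is required. We do not prove the Lu--Tian conjecture in full: the potential of a metric without logarithmic term is real analytic, but we have no lower bound for its radius.

\subsection{Earlier work and the new steps}
We use the real analytic form of the Szeg\H o parametrix \cite{Kas,Del}, the principal values of Herrera and Lieberman \cite{HL}, and classical results on analytic sets \cite{Chi,Siu}. Theorem~\ref{thm:C} also uses the local rigidity theorems of \cite{LT,LS}.

The new ingredient is an identity, which we call a lacuna by analogy with hyperbolic equations: on the level sets $\{t=\tau\}$ with $\tau>0$, the principal value of $S(\cdot,x)$ is orthogonal to the holomorphic functions. We show that the lacuna below a level lets the kernel cross that level, and that the lacuna then survives the crossing. Two ideas are borrowed. Lemma~\ref{lem:division} is a quantitative form of the fact, basic to Kashiwara's approach \cite{Kas}, that holomorphic microdifferential operators generate all analytic conormal amplitudes from the surface measure. The class of distributions in Section~\ref{sec:persist} is modeled on Nilsson functions and on Barlet's fiber integrals \cite{Bar}.

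\subsection{Organization}
Section~\ref{sec:cone} states the continuation theorem in the form in which it is proved. Section~\ref{sec:lacuna} establishes the lacuna near $X$, and Section~\ref{sec:estimate} turns it into an exponential estimate. Sections~\ref{sec:cross} and~\ref{sec:persist} are the two halves of the continuity argument. Section~\ref{sec:circle} proves Theorems~\ref{thm:B} and~\ref{thm:C}. Two lemmas are deferred to Appendix~\ref{app}.

\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item $Y_\tau=\{t<\tau\}$. Balls $B(p,d)\subset Y$ refer to the product metric.
\item A meromorphic function is identified with its principal value distribution.
\item A \emph{cut-off of order $m$} at scale $r$ is one with $|\partial^\alpha\chi|\le(Cm/r)^{|\alpha|}$ for $|\alpha|\le m$; see \cite[Thm.~1.4.2]{Hor}.
\item $\WF$ is the analytic wave front set.
\end{itemize}

\section{The cone and the analytic Szeg\H o kernel}\label{sec:cone}

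The cone has holomorphic charts $(s,z)\in\C\times\C^n$ in which
\begin{equation}\label{eq:chart}
t=s+\bar s+\varphi(z),
\end{equation}
where $\varphi$ is a transverse K\"ahler potential. The field $E=\partial_s$ is globally defined, $T=i(E-\bar E)$, and the translations in $t$ are biholomorphic. Adding a vertex at $t=-\infty$ makes $Y$ a normal Stein space with plurisubharmonic exhaustion $e^t$ \cite{vC}.

Suppose that the potentials $\varphi$ are real analytic, and let $S$ be the Szeg\H o kernel of a real analytic $T$-invariant volume form $dV$. The analytic parametrix states that $S(\cdot,x)$ extends holomorphically across $X\setminus\{x\}$, and that near the diagonal of $X$
\begin{equation}\label{eq:param}
S=\Phi\,\rho^{-n-1}+\Psi\log\rho,\qquad\Phi(x,x)\ne0.
\end{equation}
Here $\rho$ is the polarization of $-t$, and $\Phi,\Psi$ are holomorphic in the first variable and antiholomorphic in the second. This goes back to Kashiwara \cite{Kas} and is proved in \cite{Del}; for circle bundles see also \cite{RSV,Cha}.

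\begin{theorem}\label{thm:main}
In this setting let $x\in X$, let $q\ne0$ be a real polynomial, and put $u=q(E)S(\cdot,x)$. If $u$ extends meromorphically to a neighborhood of $x$, then it extends meromorphically to $Y$. Its polar set $W$ has the two properties stated in Theorem~\ref{thm:A}.
\end{theorem}

The polynomial $q$ allows us to treat Bergman kernels as well. We fix $u$ until the end of Section~\ref{sec:persist}.

Choose the chart \eqref{eq:chart} centered at $x$, with $\varphi=|z|^2+O(|z|^3)$ free of purely holomorphic and antiholomorphic terms. Then $\rho(\cdot,x)=-s$. By hypothesis there is $\tau_0>0$ such that $u$ is meromorphic on $Y_{\tau_0}$ with polar set $\{s=0,\ \varphi<\tau_0\}$, and near this set
\begin{equation}\label{eq:polar}
u=\sum_{j=0}^{J}j!\,b_j(z)(-s)^{-j-1}+\text{a holomorphic function}.
\end{equation}
We take $\tau_0$ so small that $\{\varphi\le\tau_0\}$ is a compact ball in the chart on which $0$ is the only critical point of $\varphi$.

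\section{The lacuna}\label{sec:lacuna}

Write $\langle v,\Theta\rangle=\int_Yv\,\Theta\,dt\,dV$. Let $\mathcal D$ be the algebra of differential operators generated by the holomorphic functions and the holomorphic vector fields on $Y$.

\begin{definition}
A distribution $v$ has a \emph{lacuna} on an open interval $I$ if $\langle Qv,G(t)\rangle=0$ for all $Q\in\mathcal D$ and $G\in\Cc(I)$.
\end{definition}

\begin{proposition}\label{prop:start}
The distribution $\bar u$ has a lacuna on $(0,\tau_0)$.
\end{proposition}

\begin{proof}
Write $s=\sigma+i\theta$ and $dV=d\theta\,d\mu(z)$. For $g$ holomorphic on $\{\varphi<\tau_0\}$ define a distribution on $(-\infty,\tau_0)$ by
\[
M_g(G)=2\pi\sum_j\int g\,\bar b_j\,\big((-\partial_t)^jG\big)(\varphi)\,d\mu .
\]
Holomorphic vector fields annihilate $\bar u$ off $W$. Near $W$, \eqref{eq:polar} and $\partial_s(1/\bar s)=\pi\delta_0(s)$ give $\partial_{z_i}\bar u=0$ and
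\begin{equation}\label{eq:residue}
\langle E\bar u,\,g\,G(t)\rangle=-M_g(G).
\end{equation}
The same formula holds for a holomorphic $g(s,z)$, with $g(0,z)$ on the right.

\emph{Step 1: $M_g=g(0)\,q(\partial_t)\delta_0$.} By the Morse lemma, the difference of the two sides has the form
\[
\mathfrak m=\sum_jc_j\delta_0^{(j)}+\mathfrak m_0(t)\mathbf 1_{t>0},
\]
with a finite sum and $\mathfrak m_0$ analytic on $[0,\tau_0)$.

Solve the first Cousin problem on the product of $Y_{\tau_0/2}$, with its vertex, and a small disc in a parameter $c$. This gives a meromorphic function $f_c$ whose only polar part is $g(z)/(c-s)$. For $c>0$ it is holomorphic near $\{t\le0\}$, so
\[
\int_Xf_c\,\bar u\,dV=(q(E)f_c)(x).
\]
We compute both sides modulo functions of $c$ which are smooth up to $c=0$. The right side is $g(0)\,q(-\partial_t)(c+t)^{-1}|_{t=0}$. On the left only the product of the two polar parts contributes, because $(c-s)^{-1}|_X$ is a distribution which depends smoothly on $c\ge0$. On $X$ we have $s=-\varphi/2+i\theta$. We may extend the integration in $\theta$ to $\mathbb R$, and
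\[
\int_{\mathbb R}\frac{j!\,d\theta}{(c+\varphi/2-i\theta)(\varphi/2+i\theta)^{j+1}}
=\frac{2\pi\,j!}{(c+\varphi)^{j+1}} .
\]
Hence the pairing of $\mathfrak m$ with $(c+t)^{-1}$, cut off near $t=0$, is smooth up to $c=0$. Its singular part is $\sum_jj!\,c_jc^{-j-1}-\mathfrak m_0(-c)\log c$, so $\mathfrak m=0$.

\emph{Step 2: operators with $Q1=0$.} Here $Q\bar u$ is supported on $W$, and equals a finite sum $\sum_i\partial_s^i(g_iE\bar u)$ with holomorphic $g_i$. By \eqref{eq:residue} and Step~1, $\langle Q\bar u,G\rangle=0$ for $G\in\Cc((0,\tau_0))$.

\emph{Step 3: multiplication by $F\in\mathcal O(Y)$.} The closure of the Reeb flow is a torus, so the eigenfunctions of $E$ span a dense subspace of $\mathcal O(Y)$. We may thus assume $EF=\lambda F$. Put $I(G)=\langle F\bar u,G\rangle$. By \eqref{eq:residue} and Step~1,
\[
I'-\lambda I=-F(x)\,q(\partial_t)\delta_0,
\qquad\text{that is,}\qquad
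(e^{-\lambda t}I)'=-F(x)\,q(\lambda+\partial_t)\delta_0 .
\]
For $t<0$ the reproducing property gives $e^{-\lambda t}I=q(\lambda)F(x)$. Therefore $I=0$ for $t>0$.
\end{proof}

\section{An exponential estimate}\label{sec:estimate}

\subsection{From holomorphic to analytic amplitudes}
Fix $p\in X$. As the cone is Stein, we can choose the following global objects:
\begin{itemize}[leftmargin=*]
\item $\zeta_0,\dots,\zeta_n\in\mathcal O(Y)$ which are coordinates centered at $p$, with $d\zeta_0(p)=\partial t(p)$;
\item holomorphic vector fields $Z_1,\dots,Z_n$ with $Z_i(p)=\partial/\partial\zeta_i$;
\item $F\in\mathcal O(Y)$ with $F(p)=1$, $dF(p)$ a positive multiple of $\partial t(p)$, and $\log|F|\le-c\operatorname{dist}(\cdot,p)^2$ on $\{-\tau_0\le t\le0\}$.
\end{itemize}
To obtain $F$, approximate the usual peak function by global functions with the same $2$-jet at $p$. Locally in $p$ these data can be chosen continuously. So the constants $\beta,\delta_1,\delta$ below are uniform in $p$.

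Put $\xi_i=Z_it$. By strict pseudoconvexity, $(\zeta,\xi,t)$ are holomorphic coordinates, centered at $p$, on the complexification of the real analytic manifold $Y$. Let $\|\cdot\|_r$ be the supremum norm on the polydisc of radius $r$ in these coordinates, and fix a small radius $\varrho$.

\begin{lemma}\label{lem:division}
There are $\beta,\delta_1>0$ and a cut-off $\chi$, equal to $1$ near $p$, with the following property. Let $v$ be a distribution near $\{-\tau_0/2\le t\le0\}$ with a lacuna on $(-\tau_0/2,0)$. Then there are $C$ and $l$ such that
\[
|\langle v,\chi F^ka\,G(t)\rangle|\le Ce^{-\delta_1k}\|a\|_\varrho\|G\|_{\mathscr C^{l+1}}
\]
for all integers $k\ge1$, all $a$ holomorphic on the polydisc, and all $G\in\Cc((-\beta^2,0))$.
\end{lemma}

\begin{proof}
Let $v$ have order less than $l$. Constants raised to the power $m$ below do not depend on $v$, $l$ or $\beta$. For $m\ge l$ and $t_1\in(-\beta^2,0)$ put
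\[
g_j=m^j\frac{(t_1-t)_+^{l+j}}{(l+j)!},\qquad D_i=\frac1m(Z_i+\operatorname{div}Z_i).
\]
The transpose of $D_i$ is $-Z_i/m\in\mathcal D$. Since $G=\pm\int G^{(l+1)}(t_1)\,g_0\,dt_1$, it suffices to estimate $\langle v,\chi F^kag_0\rangle$ uniformly in $t_1$.

\emph{Step 1: division.} Write $a=a(0)+\sum\zeta_ia_i'+\sum\xi_ia_i''+ta'''$. The quotients are bounded by $C\|a\|_r$ on any polydisc of radius $r\in[\varrho/2,\varrho]$. Then
\begin{align*}
ag_j={}&a(0)g_j+\sum_i\zeta_i(a_i'g_j)+t_1(a'''g_j)-\sum_iD_i(a_i''g_{j+1})\\
&+\Big(\sum_iD_ia_i''-\frac{l+j+1}{m}\,a'''\Big)g_{j+1}.
\end{align*}
Repeat this $m$ times on the new amplitudes, reducing the radius by $\varrho/2m$ each time. The factor $1/m$ in $D_i$ compensates the Cauchy estimate. We obtain
\begin{equation}\label{eq:words}
ag_0=\sum_{|w|<m}c_w\,w(g_{j(w)})+\sum_{|w|=m}w(a_wg_{j(w)}),
\qquad|c_w|,\ \|a_w\|_{\varrho/2}\le C^m\|a\|_\varrho .
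\end{equation}
Here $w$ runs over the words in the letters $\zeta_i$, $t_1$, $-D_i$ and $1$, and $j(w)$ counts the letters of the last two kinds.

\emph{Step 2: the remainder.} Give an expression $\sum_jA_jg_j$ the norm $\sum_j\beta^{2j}\|A_j\|_r$, where $r\in[\beta/2,\beta]$. The letters $\zeta_i$ and $t_1$ multiply this norm by at most $\beta$. Since
\[
D_i(Ag_j)=(D_iA)g_j-\xi_iAg_{j-1},
\]
the letter $D_i$ multiplies it by at most $C/\beta$, if the radius is reduced by $\beta/2m$. Each letter $D_i$ or $1$ also contributes a factor $\beta^2$ through $g_{j(w)}$. So the last sum in \eqref{eq:words} has norm at most $(C\beta)^m\|a\|_\varrho$.

For $t\ge-\beta^2$, the function $g_j$ and its derivatives of order less than $l$ are bounded by $(m\beta^2)^j/j!\le\beta^{2j}e^m$. Fix $\beta$ small, and take $\chi$ supported where all coordinates are less than $\beta/4$ and $|t|<\beta^2$. On the support of $\chi$ the remainder is then $O(e^{-m})\|a\|_\varrho$ in $\mathscr C^{l-1}$.

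\emph{Step 3: the main term.} Let $\kappa(t)$ be a cut-off of order $2m$ which vanishes for $t\le-3\tau_0/8$ and equals $1$ for $t\ge-\tau_0/4$. The function
\[
\Theta=\sum_{|w|<m}c_w\,w(\kappa g_{j(w)})
\]
is defined on all of $Y$. Approximating $\kappa g_{j(w)}$ by smooth functions in $\mathscr C^{l+j(w)-1}$ and using the lacuna, we get $\langle v,F^k\Theta\rangle=0$. Cauchy estimates on the compact shell bound $\Theta$ in $\mathscr C^{l-1}$ by $C_lm^lC^m\|a\|_\varrho$. Finally $|F|\le1$ on the shell, and $|F|\le e^{-c}$ there outside $\{\chi=1\}$. Thus
\[
|\langle v,\chi F^kag_0\rangle|\le C_v(km)^l\big(e^{-m}+C^me^{-ck}\big)\|a\|_\varrho .
\]
Take for $m$ the integer part of a small multiple of $k$.
\end{proof}

\subsection{Decay in thin boxes}
We need a form of Lemma~\ref{lem:division} which no longer refers to $X$. On $\C\times\C^r$, with coordinates $(s,z)$ and $s=\sigma+i\theta$, put for $0<\varepsilon,d<1$
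\begin{gather*}
K(\varepsilon,d)=\{-2\varepsilon d\le\sigma\le-\varepsilon d,\ |\theta|\le d,\ |z|\le d\},\\
\|\Theta\|_{m,\Lambda}=\max_{j+|\alpha|\le m}\Lambda^{-j-|\alpha|}\sup\big|(\varepsilon\partial_\sigma)^j\partial_{\theta,z,\bar z}^\alpha\Theta\big| .
\end{gather*}

\begin{definition}
A distribution $v$ is \emph{$\delta$-decaying at scale $(\varepsilon,d)$} if there is $C$ such that
\[
\Big|\int v\,e^{k\bar s}\,\Theta\Big|\le Ck^Ce^{-m}\|\Theta\|_{m,\delta k}
\]
for all smooth $\Theta$ supported in $K(\varepsilon,d)$ and all integers $k,m$ with $C\le m\le\delta dk$. The integral uses Lebesgue measure. We call $v$ \emph{decaying} if there is one $\delta>0$ for which this holds for every $\varepsilon$ and all $d\le d(\varepsilon)$.
\end{definition}

\begin{proposition}\label{prop:decay}
There is $\delta>0$ such that, for every $v$ as in Lemma~\ref{lem:division}, the conjugate $\bar v$ is $\delta$-decaying at all scales with $d\le\delta\varepsilon$, in the coordinates $s=\log F$, $z=(\zeta_1,\dots,\zeta_n)$.
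\end{proposition}

\begin{proof}
Let $\|\Theta\|_{m,\delta k}\le1$. We have $t=c'\sigma+O(|s|^2+|z|^2)$ with $c'>0$. Replace the coordinate $\sigma$ by $t/c'$. In the variables $(\sigma/\varepsilon d,\theta/d,z/d)$ this change is holomorphic on a fixed complex neighborhood of the box, and is within $O(d/\varepsilon)$ of the identity there. So $\Theta$ is supported in $\{-\beta^2<t<0\}\cap\{\chi=1\}$. In the new coordinates its derivatives of order $i\le m$, with the same weight $\varepsilon$, are bounded by $(C\delta k+Cm/d)^i\le(2C\delta k)^i$.

Take the Fourier transform in $(\theta,z)$, and split $\Theta=\chi\Theta_1+\chi\Theta_2$ at the frequency $\delta_2k$. For small $\delta_2$, the plane waves in $\Theta_1$ have $\|\cdot\|_\varrho\le e^{\delta_1k/2}$. Lemma~\ref{lem:division} applies to each of them, with the analytic ratio of the two volume forms included in $a$. The contribution of $\Theta_1$ is therefore $O(k^Ce^{-\delta_1k/2})$.

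If $\delta$ is small compared with $\delta_2$, integration by parts shows that $\Theta_2=O(k^Ce^{-m})$ in $\mathscr C^l$. Since $|F|\le1$ on the support of $\chi\Theta_2$, the proposition follows.
\end{proof}

A \emph{polarization} of $v$ on an open set $H$ is a function $V$ on $H\times H$, holomorphic in the first variable and antiholomorphic in the second, with $V(\zeta,\zeta)=v(\zeta)$.

\begin{lemma}[Extension in one variable]\label{lem:onevar}
Given $\delta>0$ and $0<c\le\frac12$, there are $0<3\varepsilon_0<\gamma<c/2$ with the following property. Let $v$ be $\delta$-decaying at a scale $(\varepsilon,d)$ with $\varepsilon\le\varepsilon_0$. Let $|z_0|\le d/2$, and suppose that $v$ has a polarization on
\[
H=\{|s|<cd,\ \sigma<-\varepsilon d/2,\ |z-z_0|<cd\}.
\]
Then, for $|\sigma+\frac32\varepsilon d|<\frac14\varepsilon d$ and $|z-z_0|<cd/4$, the function $\theta\mapsto v(\sigma+i\theta,z)$ extends holomorphically to $\{|\theta|<\gamma d,\ \operatorname{Im}\theta\le0\}$.
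\end{lemma}

\begin{proof}
Put $\psi(\theta)=i\theta+\theta^2/d$ and $m=\lfloor\gamma_1dk\rfloor$, with $\gamma_1$ small in terms of $\delta$ and $c$. Let $\vartheta(\theta)$ be a cut-off of order $m$, equal to $1$ for $|\theta|\le cd/4$ and supported in $|\theta|\le cd/2$. Define
\[
f_k(\sigma,z)=\int v(\sigma+i\theta,z)\,e^{-k\psi(\theta)}\psi'(\theta)\vartheta(\theta)\,d\theta .
\]
In the variables $X=(\sigma/\varepsilon d,z/d)$, the polarization makes $f_k$ holomorphic in a complex neighborhood of radius depending only on $c$, with a bound independent of $k$. Let $\chi_m(X)$ be a cut-off of order $m$, equal to $1$ on the parameter set of the statement and supported in its double.

For $|\eta|\le\delta dk/4$ use the test function
\[
\Theta=\chi_m\,\vartheta\,\psi'\,e^{-k\theta^2/d-k\sigma-i\eta\cdot X}.
\]
The $j$-th derivative of the Gaussian is at most $(C\sqrt{km/d})^j$ for $j\le m$. So $\|\Theta\|_{m,\delta k}\le Ce^{2\varepsilon dk}$ if $\gamma_1$ and $\varepsilon$ are small. Hence the Fourier transform of $\chi_mf_k$ at $\eta$ is $O(k^Ce^{2\varepsilon dk-m})$. For $|\eta|>\delta dk/4$ it is $O((Cm/|\eta|)^m)$, by analyticity. Fourier inversion gives $f_k=O(e^{-\gamma_1dk/2})$ where $\chi_m=1$, provided $\varepsilon\le\gamma_1/8$.

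Replacing $\vartheta$ by the indicator function of $|\theta|\le cd/2$ changes $f_k$ by $O(e^{-c^2dk/16})$. Call the result $\tilde f_k$. For $\theta_0$ near the positive imaginary axis,
\[
\sum_{k\ge0}\tilde f_k\,e^{k\psi(\theta_0)}
=\int_{-cd/2}^{cd/2}\frac{v(\sigma+i\theta,z)\,\psi'(\theta)\,d\theta}{1-e^{\psi(\theta_0)-\psi(\theta)}} .
\]
The integral is holomorphic in $|\theta_0|<cd/2$ off the real axis, and jumps by $\pm2\pi i\,v$ across it. The series continues its upper branch to a disc $|\theta_0|<\gamma d$, with $\gamma=\gamma(\delta,c)$. The difference of the two branches is the required extension.
\end{proof}

\section{Crossing a level set}\label{sec:cross}

In this section $\tau_0\le\tau_*\le\infty$. We assume that $u$ is meromorphic on $Y_{\tau_*}$, with polar set $W$, and that $\bar u$ has a lacuna on $(0,\tau_*)$.

\begin{lemma}[Uniform transversality]\label{lem:cone}
There are $c_0,d_0>0$, independent of $\tau_*$, such that:
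\begin{enumerate}[label=\rm(\alph*)]
\item If $\tau=t(p)\in[\tau_0/2,\tau_*]$, $d\le d_0$, and $u$ has no pole in $B(p,d)\cap Y_\tau$, then $u$ extends from this set holomorphically to $B(p,c_0d)$.
\item $\big|dt|_W\big|\ge c_0$ at all regular points of $W$ with $t>\tau_0/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\tau<\tau_*$. Translate $\{t=\tau\}$ to $X$ and apply Proposition~\ref{prop:decay}. Then use Lemma~\ref{lem:onevar} with $c=\frac12$, $z_0=0$, $\varepsilon=\varepsilon_0$, the polarization $V(\zeta,\omega)=u(\zeta)$, and a small fixed multiple $d'$ of $d$. For each $|z|<d'/8$, the function $u(\cdot,z)$ extends to the disc of radius $\gamma d'$ about $-\frac32\varepsilon d'$. By Hartogs' lemma the extension is jointly holomorphic. Its domain contains a ball about $p$ of radius proportional to $d$. For $\tau=\tau_*$ apply this at points just below $p$.

(b) Suppose that $\big|dt|_W\big|<\epsilon$ at a regular point $y$. Let $p$ be the translate of $y$ with $t(p)=t(y)-h$. For small $h>0$, the set $W\cap Y_{t(p)}$ has distance at least $h/2\epsilon$ from $y$. If $\epsilon$ is below a fixed constant, (a) extends $u$ holomorphically to a ball about $p$ which contains the pole $y$. This is a contradiction.
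\end{proof}

\begin{proposition}\label{prop:cross}
If $\tau_*<\infty$, then $u$ extends meromorphically to $Y_\tau$ for some $\tau>\tau_*$.
\end{proposition}

\begin{proof}
By compactness and the identity theorem, it suffices to extend $u$ near each $p$ with $t(p)=\tau_*$. Take a small chart centered at $p$ with
\[
t-\tau_*=2\re s+\varphi(z),\qquad\varphi=|z|^2+O(|z|^3).
\]
In this chart $Y_{\tau_*}$ is convex. By Lemma~\ref{lem:cone}(b), $\big|ds|_W\big|$ is bounded below. So the slices $W_s=\{z:(s,z)\in W\}$ are divisors, and at regular points of $W$ their normal velocity in $s$ is bounded by a constant $L$. Let $\vol$ denote $(2n-2)$-dimensional volume with multiplicities.

\emph{Step 1: comparison of slices.} We claim that
\begin{equation}\label{eq:slices}
\vol\big(W_{s_1}\cap B(z_1,r)\big)\le\vol\big(W_{s_0}\cap B(z_1,r+L|s_1-s_0|)\big)
\end{equation}
whenever the two closed balls, in their respective slices, lie in the chart and in $Y_{\tau_*}$. Let $\omega_0$ be the Euclidean K\"ahler form in $z$, and let $e$ be the direction of $s_1-s_0$. Put $\chi=\kappa\big(|z-z_1|+L\re(\bar e(s-s_0))\big)$, where $\kappa$ is a smooth nonincreasing approximation of the indicator function of $(-\infty,r+L|s_1-s_0|)$. The function $s\mapsto\int_{W_s}\chi\,\omega_0^{n-1}$ is continuous near the segment $[s_0,s_1]$. Since the current $[W]$ is closed, its differential is $s_*(d\chi\wedge\omega_0^{n-1}\wedge[W])$. By the velocity bound, its derivative in the direction $e$ is nonpositive. This gives \eqref{eq:slices}.

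\emph{Step 2: a circle which avoids $W$.} For large $j$ put $r_j=2^{-j}$, $s_j=-r_j^2$ and
\[
A_j=r_j^{2-2n}\vol\big(W_{s_j}\cap B(0,r_j)\big).
\]
By \eqref{eq:slices} and Lelong's monotonicity formula, $A_{j+1}\le(1+2Lr_j)^{2n-2}A_j$. So the $A_j$ are bounded. By Bishop's theorem \cite[\S15]{Chi}, a subsequence of the sets $r_j^{-1}W_{s_j}$ converges in the unit ball to a hypersurface or to the empty set. Choose a circle $\mathcal C$ centered at $0$, in a complex line, which lies in the unit ball and avoids the limit.

Along the subsequence, $W_{s_j}$ has distance at least $c_1r_j$ from $r_j\mathcal C$. There is then $c_2>0$ such that, for large $j$, $W$ misses
\[
Y_{\tau_*}\cap\{|s|<c_2r_j,\ \operatorname{dist}(z,r_j\mathcal C)<c_2r_j\}.
\]
Indeed, if $(s,z)\in W$ lay in this set, \eqref{eq:slices} with arbitrarily small $r$ would give points of $W_{s_j}$ within $L(c_2r_j+r_j^2)+r$ of $z$.

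\emph{Step 3: a Hartogs figure.} Apply Lemma~\ref{lem:cone}(a) at the boundary points $(-\varphi(z)/2,z)$, $z\in r_j\mathcal C$. Since $\varphi(z)=O(r_j^2)$, for large $j$ the function $u$ extends holomorphically to
\[
\{|s|<c_3r_j,\ \operatorname{dist}(z,r_j\mathcal C)<c_3r_j\}.
\]
The extension is single valued, because on each disc $z=\text{const}$ it is determined by its values for $\re s<-r_j^2$. For such $s$, the function $u$ is meromorphic near the whole disc bounded by $r_j\mathcal C$. Levi's theorem \cite[Ch.~1]{Siu} says that a meromorphic function on a Hartogs figure extends to the enveloping polydisc. Here that polydisc contains $p$.
\end{proof}

\section{Persistence of the lacuna: proof of Theorem~\ref{thm:A}}\label{sec:persist}

The continued polar set may be singular on $\{t=\tau_*\}$, and this could destroy the lacuna. We exclude it by integrating out the variables $z$ one at a time, within the following class.

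\begin{definition}\label{def:regular}
Let $U$ be a polydisc about $0$, and let $\Delta\subset U$ be a hypersurface or empty. A distribution $v$ on $U$ is \emph{$\Delta$-regular} if:
\begin{enumerate}[label=\rm(R\arabic*)]
\item $v$ is real analytic off $\Delta$, and its local polarization $V(\zeta,\omega)$ continues along every path in $(U\setminus\Delta)^2$;
\item each branch of $V$ is bounded on $B\times A$ whenever $B\subset U\setminus\Delta$ is a compact ball and $A\subset U\setminus\Delta$ is simply connected, subanalytic and relatively compact in $U$;
\item $\kappa(|f|/\epsilon)\,v\to v$ as $\epsilon\to0$, for every local holomorphic $f\not\equiv0$ and every smooth $\kappa$ which is $0$ near $0$ and $1$ near $\infty$.
\end{enumerate}
\end{definition}

A meromorphic function $u$ is regular with respect to its polar set. Indeed $V(\zeta,\omega)=u(\zeta)$, and (R3) is the standard property of principal values \cite{HL}. The next two lemmas are proved in Appendix~\ref{app}.

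\begin{lemma}[Tangent components]\label{lem:remove}
Let $v$ be $\Delta$-regular and decaying near $0\in\C\times\C^r$. Then, on a smaller polydisc, $v$ is $\Delta_2$-regular, where the tangent cone of $\Delta_2$ at $0$ does not contain $\{s=0\}$.
\end{lemma}

\begin{lemma}[Fiber integrals]\label{lem:push}
Let $v$ be $\Delta$-regular on $U=U'\times\{|y|<2\varrho\}$, with $\Delta\subset\{|y|<\varrho/2\}$. Let $a$ have a polarization on $U$. Then $v_a=\int_{|y|<\varrho}av$ is $\Delta'$-regular on $U'$, where $\Delta'$ is the discriminant locus of $\Delta$.
\end{lemma}

\begin{proposition}\label{prop:WF}
If $v$ is $\Delta$-regular and decaying near $0\in\C\times\C^r$, then $(0,\pm d\sigma)\notin\WF(v)$.
\end{proposition}

\begin{proof}
We use induction on $r$. By Lemma~\ref{lem:remove} we may assume that the tangent cone of $\Delta$ does not contain $\{s=0\}$. If $r=0$, this means that $v$ is analytic at $0$.

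Let $r\ge1$. After a linear change $z=(z',y)$, which preserves the decay property, we have $\Delta\subset\{|y|\le M|\zeta'|\}$ near $0$, where $\zeta'=(s,z')$. Shrink $U$ so that Lemma~\ref{lem:push} applies.

\emph{Step 1: each $v_a$ is decaying.} Let $\Theta(\zeta')$ be supported in $K(\varepsilon,d)$, with $\|\Theta\|_{m,\delta'k}\le1$ and $m\le\delta'dk$. Put $M_1=10M+10$. Let $\chi_m(y)$ be a cut-off of order $m$, equal to $1$ for $|y|\le M_1d/2$ and supported in $|y|\le3M_1d/4$.

The function $a\chi_m\Theta$ is supported in $K(\varepsilon/M_1,M_1d)$. Its norm $\|\cdot\|_{m,\delta k}$ is bounded if $\delta'/\delta$ is small. Its contribution is therefore $O(k^Ce^{-m})$.

The rest is $\int h_me^{k\bar s}\Theta$, where $h_m=\int_{|y|<\varrho}(1-\chi_m)av$. For $|y|\ge M_1d/2$, the ball $\{|\zeta'|<5d\}\times\{y\}$ avoids $\Delta$. By (R1), $|\partial_\theta^jh_m|\le C_d\,j!\,d^{-j}$ on the box, uniformly in $m$. Integrating by parts $m$ times in $\theta$ bounds the rest by
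\[
C_d\,k^{-m}(m/d+\delta'k)^m\le C_d(2\delta')^m\le C_de^{-m}.
\]

\emph{Step 2: uniformity in $a$.} By induction, $(0,\xi_0)\notin\WF(v_a)$ for $\xi_0=\pm d\sigma$. Fix a cut-off $\chi(\zeta')$ near $0$. By the FBI characterization of $\WF$ \cite{Sjo}, there is $j$, depending on $a$, with
\[
\Big|\int v_a\,\chi\,e^{-ik\xi\cdot\zeta'-k|\zeta'-\zeta_0'|^2}\Big|\le je^{-k/j}
\qquad\text{for }k\ge1,\quad|\zeta'_0|,\ |\xi-\xi_0|\le1/j .
\]
For fixed $j$ these inequalities define a closed, convex, symmetric subset of the Banach space of functions $a$ with bounded polarization on $U$. By Baire's theorem, the bound $Ce^{-k/j}\|a\|$ holds with a single $j$.

Now take $a=e^{-ik\eta\cdot y-\epsilon k|y-y_0|^2}$, with $|\eta|,|y_0|\le\epsilon$. Its norm is at most $e^{C\epsilon k}$. For small $\epsilon$, an FBI transform of $v$ thus decays exponentially near $(0,\xi_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
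Let $\tau_*$ be the supremum of the $\tau$ such that $u$ is meromorphic on $Y_\tau$ and $\bar u$ has a lacuna on $(0,\tau)$. By Proposition~\ref{prop:start}, $\tau_*\ge\tau_0$.

Suppose that $\tau_*<\infty$. By Proposition~\ref{prop:cross}, $u$ is meromorphic beyond this level. By Propositions~\ref{prop:decay} and~\ref{prop:WF}, $(p,\pm dt)\notin\WF(u)$ whenever $t(p)=\tau_*$. By compactness the same holds for $t(p)$ in an open interval $I$ about $\tau_*$. It also holds for $Q\bar u$, for every $Q\in\mathcal D$. The map $t$ is a proper analytic submersion, so the direct image $G\mapsto\langle Q\bar u,G(t)\rangle$ is real analytic on $I$ \cite[\S8.5]{Hor}. It vanishes to the left of $\tau_*$, hence on $I$. This contradicts the definition of $\tau_*$.

Thus $\tau_*=\infty$, and the bound on $dt|_W$ is Lemma~\ref{lem:cone}(b).

Finally, suppose that $W$ has a component $W_1$ which does not pass through $x$. Then $t$ attains a minimum on $W_1$, at a point $p$ with $t(p)\ge\tau_0$. The tangent of every holomorphic arc in $W_1$ through $p$ lies in $\ker\partial t(p)$. So this hyperplane is the tangent cone of $W_1$; choose coordinates in which it is $\{s=0\}$. Over balls $B(z_0,c|z_0|)$, with $z_0\to0$ in a generic direction, $W_1$ consists of graphs $s=h(z)$ with $h=o(|z_0|)$. By Cauchy's estimate, $dt|_{W_1}\to0$ along these graphs. This contradicts Lemma~\ref{lem:cone}(b).
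\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \cite[Thm.~1]{PS}, the restriction of $S$ to the Reeb orbit of $x$ is, for small $\theta$ and modulo a smooth function,
\[
S(e^{\theta T}x,x)=\int_0^\infty e^{ik\theta}\,b(x,k)\,dk,
\qquad b\sim\frac1{2\pi^{n+1}}\sum_ja_j(g^T)(x)\,k^{n-j}.
\]
So the Taylor coefficients of its logarithmic coefficient are nonzero multiples of the $a_j(g^T)(x)$, $j\ge n+1$. This shows that (iii) implies (ii).

Assume (ii). By \cite[Thm.~3.1]{LT}, the leading part of $a_{n+1}$ is a nonzero multiple of $\Delta^n$ applied to the scalar curvature. So $a_{n+1}=0$ is an analytic elliptic equation for $\varphi$, and $\varphi$ is real analytic \cite{Mor}. Hence \eqref{eq:param} holds. By the first paragraph, $\Psi(\cdot,x)$ vanishes on the Reeb orbit of $x$, and so on its complexification. By invariance under the Reeb flow, $\Psi$ vanishes on the diagonal of $Y$ near $X$, hence identically. Theorem~\ref{thm:main} with $q=1$ gives (iii) and the assertions on $W$.
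\end{proof}

\section{Circle bundles: proofs of Theorems~\ref{thm:B} and~\ref{thm:C}}\label{sec:circle}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $x\in X$ lies over $z$, then $2\pi S(\lambda x,x)=\sum_kB_k(z)\lambda^k$ for $|\lambda|<1$. Suppose that $a_j=0$ for $j\ge n+1$. The fiber through $x$ is not contained in $W$, so Theorem~\ref{thm:A} continues this function meromorphically to $\C$. The residue theorem gives \eqref{eq:exp}.

Conversely, suppose that the generating function is meromorphic. As $S$ is smooth off the diagonal, $\lambda=1$ is its only pole with $|\lambda|\le1$. So $B_k(z)$ is a polynomial in $k$ up to an exponentially small error, and $a_j(z)=0$ for $j\ge n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Here $Y=\C^{n+1}\setminus\{0\}$ and $t=\log|v|^2+f$. Let $f$ be analytic of radius $R\ge4$, and normalize $\max f=0$.

In case (a) take $u=S(\cdot,x)$. In case (b) write the Lebesgue measure as $e^{(n+1)t}dt\,dV$, and let $S$ be the Szeg\H o kernel of $dV$. Comparing norms of homogeneous polynomials gives $K_\Omega=(E+n+1)S$. The logarithmic coefficient $(E+n+1)\Psi$ of $K_\Omega$ is analytic, and on the diagonal it is flat along $X$. So it is zero, and we take $u=K_\Omega(\cdot,x)$. In both cases Theorem~\ref{thm:main} applies to $u$, for every $x\in X$.

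The set
\[
\big\{v:\ ([v],[x])\in O_R,\ \ \langle v,x\rangle\,e^{\tilde f([v],[x])}=1\big\}
\]
is a holomorphic graph over a ball, and near $x$ it coincides with $W$. As $W$ is a closed analytic subset of $Y$, the whole graph lies in $W$. But $u$ is holomorphic on $\{t<0\}$, so $t\ge0$ on the graph. This says that
\[
\re\tilde f(z,w)\le\tfrac12\big(f(z)+f(w)\big)+\log R\le\log R\qquad\text{on }O_R .
\]

For fixed $w$, the slice of $O_R$ is the ball of radius $\sqrt{R^2-1}$ in the affine chart centered at $w$. The Borel--Carath\'eodory inequality gives
\begin{equation}\label{eq:BC}
|\tilde f(z,w)-f(w)|\le\frac CR(\log R+\osc f)\qquad\text{on }O_2 .
\end{equation}
Since $\tilde f(w,z)=\overline{\tilde f(z,w)}$, twice this bound holds for $|f(z)-f(w)|$ on $O_2$. Any two points of $\CP^n$ are joined by two such steps. For large $R$ it follows that $\osc f\le CR^{-1}\log R$. By \eqref{eq:BC} and Cauchy's estimates,
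\[
\|f\|_{\mathscr C^l}\le C_{n,l}\,R^{-1}\log R\qquad\text{for every }l .
\]

The local rigidity theorems give the conclusion of (a) when $\|f\|_{\mathscr C^{2n+4}}$ is below a dimensional constant \cite[Thm.~1.2]{LT}. They give that of (b) when $\|f\|_{\mathscr C^l}$ is below a dimensional constant, for some $l=l(n)$ \cite[Thm.~1.3]{LS}. It remains to take $R_n$ large.
\end{proof}

\appendix
\section{Proofs of the lemmas on regular distributions}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:remove}]
Shrink $U$ so that the irreducible components of $\Delta$ are those of its germ at $0$. Let $\Delta_1$ be the union of the components whose tangent cone contains $\{s=0\}$, and let $\Delta_2$ be the union of the others.

Choose a unit vector $z^*$ such that $(0,z^*)$ lies on no component of the tangent cone of $\Delta$ other than $\{s=0\}$. Put $z_0=dz^*/2$ and
\[
P=\{|s|<cd,\ |z-z_0|<cd\}.
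\]
If $r=0$, omit the variable $z$. For a suitable $c$, every $\varepsilon$ and all small $d$, we have $\Delta\cap P\subset\Delta_1\cap\{|s|<\varepsilon d/2\}$, and every component of $\Delta_1$ meets $P$. The set $H$ of Lemma~\ref{lem:onevar} is convex and avoids $\Delta$. By (R1) that lemma applies. Choose a ball in $\{|z-z_0|<cd/4\}$ over which $\Delta\cap P$ consists of disjoint graphs $s=h_i(z)$. Every component of $\Delta_1$ contains one of them.

\emph{Step 1: the first variable.} By Lemma~\ref{lem:onevar},
\[
s\longmapsto V\big((s,z),(2\sigma-\bar s,z)\big)
\]
extends holomorphically over $|s|<\varepsilon d$. The second argument stays in $H$. Thus the monodromy about each $h_i(z)$ is trivial, and the negative Laurent coefficients vanish, for an open set of real parameters $(\sigma,z)$. Both conditions are holomorphic in the complexified parameters. So $V(\zeta,\omega)$ extends in $\zeta$ across the graphs, for $\omega$ in an open set. By the identity theorem, the same holds after any continuation in $\omega$.

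\emph{Step 2: all branches.} Since $v$ is single valued, $V$ returns to itself when both variables traverse the same loop. Hence every branch of $V$ can be reached by moving $\omega$ alone, and also by moving $\zeta$ alone. The first fact and Step~1 show that every branch extends in $\zeta$ across the graphs.

For the original branch, the monodromy in $\omega$ about a graph is inverse to that in $\zeta$, so it is trivial. By continuation in $\zeta$ it is trivial for every branch. By (R2), every branch then extends in $\omega$ across the graphs as well.

\emph{Step 3: removal of $\Delta_1$.} The loops about the graphs normally generate the kernel of $\pi_1(U\setminus\Delta)\to\pi_1(U\setminus\Delta_2)$. The vanishing of the negative Laurent coefficients propagates along the part of each component of $\Delta_1$ where $\Delta$ is smooth, which is connected. The remaining points have codimension two and are removable. So $V$ continues along all paths in $(U\setminus\Delta_2)^2$.

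By (R3), $v(\zeta)=V(\zeta,\zeta)$ as distributions also across $\Delta_1\setminus\Delta_2$. Property (R2) for $\Delta_2$ follows from that for $\Delta$, by a finite subanalytic triangulation and continuity in $\omega$, and by the maximum principle in $\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:push}]
The product $av$ is $\Delta$-regular, so we may take $a=1$. Property (R3) passes to the fiber integral, since $f$ can be pulled back to $U$.

\emph{Property \textup{(R1)}.} For $\zeta'\notin\Delta'$, let $y_i(\zeta')$ be the points of $\Delta$ over $\zeta'$. Let $D$ be the disc $|y|\le\varrho$ with small disjoint open discs about these points removed. Let $\Gamma:D\to\{|y|\le\varrho\}$ be the identity away from the removed discs, and let it stretch an annulus about each of them radially, collapsing the inner circle to $y_i$.

Start from $\omega'=\zeta'$ and let $(\zeta',\omega')$ move in $(U'\setminus\Delta')^2$. Deform $D$ and $\Gamma$ by isotopy, so that $\Gamma$ fixes the outer circle, collapses the inner circles to the points $y_i(\omega')$, and avoids these points elsewhere. Put
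\[
V'(\zeta',\omega')=\frac i2\int_DV\big((\zeta',y),(\omega',\Gamma(y))\big)\,dy\wedge d\overline{\Gamma(y)} .
\]
The form $V\,dy\wedge d\bar\eta$, where $\eta$ is the last coordinate of $\omega$, is holomorphic of top degree in $(y,\bar\eta)$. By (R2) it is bounded near the part of the boundary where $\eta=y_i(\omega')$, and that part contributes nothing to Stokes' formula. So $V'$ does not depend on the isotopy. Locally we can keep $D$ fixed and let $\Gamma$ depend holomorphically on $\omega'$. Hence $V'$ is holomorphic in $\zeta'$ and antiholomorphic in $\omega'$, and it continues along all paths.

It remains to identify $V'$ on the diagonal. Translate $y_i$ to $0$, and consider the annulus $\{\eta=y,\ \epsilon\le|y|\le\varrho_1\}$. Deform it, keeping $y\bar\eta$ fixed, to
\[
\{|y|=\varrho_1,\ \eta=by,\ \epsilon^2/\varrho_1^2\le b\le1\}.
\]
Its inner boundary moves in the curve $y\bar\eta=\epsilon^2$, so the integral does not change. Letting $b$ run down to $0$ changes the integral by $O(\epsilon^2)$, by (R2), and produces a chain homologous to the one defining $V'$. Therefore
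\[
V'(\zeta',\zeta')=\lim_{\epsilon\to0}\int_{|y|<\varrho,\ \min_i|y-y_i|>\epsilon}v
\]
locally uniformly off $\Delta'$. By (R3) this limit is the fiber integral of the distribution $v$.

\emph{Property \textup{(R2)}.} Let $\zeta'$ lie in a small ball, so that $D$ is fixed, and let $\omega'$ lie in a set $A$ as in (R2). By Hardt's triviality theorem \cite[Ch.~9]{vdD}, $A$ has a finite partition into subanalytic cells over each of which $\Gamma$ can be chosen continuous and subanalytic in $(\omega',y)$. The graphs of $\Gamma$ form a bounded subanalytic family, so their areas are bounded. After a further finite subdivision, the map $(\omega',y)\mapsto(\omega',\Gamma(y))$ sends each piece off the inner circles into a simply connected subanalytic subset of $U\setminus\Delta$. By (R2) for $v$ the integrand is bounded, and so is $V'$.
\end{proof}

\end{document}
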